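# Inner Galois orbits in Hecke orbits and Hodge classes on abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hodge classes on an abelian variety over a number field, and more generally the rational Hodge substructures of its cohomology, are determined by the finite places. A de Rham class is a Hodge class as soon as the $p$-adic comparison isomorphism takes it to a Tate class at almost every place. This is the converse of the theorems of Deligne, Blasius and Wintenberger. It holds with no assumption on the dimension, the endomorphisms or the reduction. As a consequence, the Mumford–Tate conjecture is equivalent to the independence of $p$ of the monodromy Lie algebras inside de Rham cohomology. The proof uses the $p$-adic distribution of Galois orbits in a Hecke orbit, for many primes $p$ at once.

## 1. Introduction.

The subject of this article is the comparison between Galois monodromy and the Mumford–Tate group.

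Let $A$ be an abelian variety of dimension $g$ over a number field $K\subset\mathbf C$, and let $\Gamma_K=\mathrm{Gal}(\overline K/K)$. We write
$$V_B=H^1(A(\mathbf C),\mathbf Q),\qquad V_p=H^1(A_{\overline K},\mathbf Q_p)=V_B\otimes\mathbf Q_p,\qquad V=H^1_{\rm dR}(A/K),$$
and we identify $V\otimes_K\mathbf C$ with $V_B\otimes\mathbf C$. Let $M\subset\mathrm{GL}(V_B)$ be the Mumford–Tate group, with Lie algebra $\mathfrak m_B$. Let $\mathfrak g_p$ be the Lie algebra of the Zariski closure of the image of $\Gamma_K$ in $\mathrm{GL}(V_p)$.

A *tensor space* $\mathbf t(V)$ is a finite direct sum of spaces $V^{\otimes a}\otimes V^{\vee\otimes b}$ with $a,b\geq0$. Using a polarisation, every $H^i(A^n)(r)$ is a direct summand of a tensor space.

For a place $v\mid p$ of $K$, extended to $\overline K$, we have the comparison isomorphism
$$c_v:\mathbf t(V_p)\otimes_{\mathbf Q_p}B_{\rm dR}\xrightarrow{\ \sim\ }\mathbf t(V)\otimes_KB_{\rm dR}.$$
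For almost all $v$, meaning all but finitely many, we also have the semilinear crystalline Frobenius $\varphi_v$ on $\mathbf t(V)\otimes K_v$.

### 1.1. Two conjectures.

Each of the following predicts that Hodge classes can be recognised at the finite places.

**Conjecture 1.1 (Mumford–Tate).** *One has $\mathfrak g_p=\mathfrak m_B\otimes\mathbf Q_p$ for every $p$.*

**Conjecture 1.2 (Ogus [Og]).** *An element of $\mathbf t(V)$ fixed by almost all the $\varphi_v$ is a Hodge class.*

Richard, Yafaev and Zamojski [RYZ] describe the limits of Galois orbits in $S$-Hecke orbits. They need the Mumford–Tate conjecture to know that these limits are supported on algebraic subvarieties. In the introduction to their second part they ask about the opposite direction: can the distribution of Galois orbits be used to determine the monodromy? We follow that direction, with the distribution taken $p$-adically.

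### 1.2. Galois and crystalline properties.

**Definition 1.3.** A $K$-subspace $S\subset\mathbf t(V)$ is

1. *crystalline at $v$* if $S\otimes K_v$ is stable under $\varphi_v$;
2. *Galois at $v$* if $S\otimes B_{\rm dR}=c_v(S_v\otimes B_{\rm dR})$ for some $\Gamma_K$-stable subspace $S_v\subset\mathbf t(V_p)$;
3. *arithmetic* if it is crystalline at almost all places, and Galois at a set of places of Dirichlet density one;
4. *Hodge* if $S\otimes\mathbf C=S_B\otimes\mathbf C$ for some rational Hodge substructure $S_B\subset\mathbf t(V_B)$.

Property (2) does not depend on the extension of $v$ to $\overline K$, and it implies (1) whenever $\varphi_v$ is defined. Property (3) makes no reference to $\mathbf C$ or to the rational structure $V_B$.

### 1.3. Main theorems.

**Theorem 1.4 (Hodge substructures).** *For every abelian variety over a number field, every arithmetic subspace of a tensor space is Hodge.*

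**Theorem 1.5 (Hodge classes).** *Let $s\in H^{2r}_{\rm dR}(A/K)(r)$, or more generally $s\in\mathbf t(V)$. Assume that, for almost all $v$, the class $c_v^{-1}(s)$ is a $\Gamma_K$-invariant class in $p$-adic étale cohomology. Then $s$ is a Hodge class.*

*It suffices to assume this for a set of places of density one, provided that $\varphi_v(s)=s$ for almost all $v$.*

**Theorem 1.6 (Independence of $p$ and Mumford–Tate).** *Conjecture 1.1 holds for $A$ if and only if, after a finite extension of $K$, there is a $K$-subspace $\mathfrak g\subset\mathrm{End}(V)$ such that*
$$c_v(\mathfrak g_p\otimes B_{\rm dR})=\mathfrak g\otimes B_{\rm dR}\quad\text{for almost all }v.$$

In particular, this last property may replace the $S$-Mumford–Tate hypothesis of [RYZ] at the moduli point of $A$.

We do not prove Conjecture 1.1 or Conjecture 1.2. Theorem 1.5 is a consequence of either one, and it is this common consequence that we establish unconditionally.

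#### 1.3.1. The converse statement.

Deligne [De2] proved that Hodge classes on $A$ are absolute Hodge. Blasius and Wintenberger [Bl] proved that their étale and de Rham components correspond under every $c_v$. Hence, after a finite extension of $K$, every Hodge class satisfies the hypothesis of Theorem 1.5, and every Hodge substructure defines an arithmetic subspace. Theorems 1.4 and 1.5 are therefore characterisations.

### 1.4. Previous work.

For $s\in\mathrm{End}(V)$, Theorem 1.5 follows from Faltings' isogeny theorem [Fa1], and also from its crystalline analogue, due to Bost [Bo]. For general tensors, the cases we know of are those in which one of the two conjectures has been proved. For Conjecture 1.1 we refer to Pink [Pi] and Commelin [Co]. Conjecture 1.2 was proved by Ogus for CM abelian varieties, and by Tang [Ta] in several cases in which the Mumford–Tate conjecture holds.

### 1.5. Origins of the method.

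The tensors under study define a formal Hodge locus $Y$ at the moduli point $x$ of $A$, and the problem is to show that $Y$ is algebraic. The criteria of Chudnovsky, André and Bost (see [Bo], [BC]) require a large archimedean uniformisation. This is unavailable here, since $Y$ lies in a bounded domain.

We use instead, for each of many primes $p$, a Galois-stable set of about $p^{\dim Y}$ Hecke translates of $x$. Most of them lie $p$-adically on $Y$, within distance $p^{-1/2p}$ of $x$. In the terminology of [RYZ], these Galois orbits are *inner*. Each prime improves the product formula by a multiple of $(\log p)/p$, and the sum of these gains diverges.

The use of Frobenius congruences at many primes goes back to Dobrowolski [Do]. We combine it with interpolation determinants, as used by Laurent, Bombieri–Pila and Salberger. The congruence in §5.3 is a form of the theory of canonical subgroups of Katz and Fargues. Xie and Yang [XY] recently reproved Faltings' theorem using Galois-stable sets confined to a $p$-adic tube, by a different mechanism.

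### 1.6. Plan of the article.

Section 2 deduces the three theorems from a statement about Lie algebras, Theorem 2.2. Section 3 states an algebraicity criterion. Section 4 constructs $Y$, and Section 5 verifies the hypotheses of the criterion. Section 6 concludes. The criterion is proved in Appendix A, which is independent of the other sections.

## 2. From monodromy envelopes to Hodge classes.

### 2.1. General assumptions.

Our hypotheses are preserved by isogenies and by finite extensions of $K$, and our conclusions are insensitive to them. We may thus assume the following.

* The variety $A$ is principally polarised, with a level $3$ structure, and $K$ contains the cube roots of unity.
* Every Hodge class in every tensor space is $\Gamma_K$-invariant and has its de Rham component defined over $K$ [De2]. By [Bl], these classes are compatible with $c_v$ and fixed by $\varphi_v$.
* The algebraic monodromy groups are connected for all $p$ [Se].

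Then $M$ has a de Rham form over $K$. We denote its Lie algebra by $\mathfrak m\subset\mathrm{End}(V)$. We have $\mathfrak g_p\subset\mathfrak m_B\otimes\mathbf Q_p$, and $\mathfrak g_p$ contains the scalars [Bog]. By [Fa1], the $\Gamma_K$-module $V_p$ is semisimple, with commutant $\mathrm{End}(A)\otimes\mathbf Q_p$.

**Definition 2.1 (Monodromy envelopes).** An *envelope* is an algebraic Lie subalgebra $\mathfrak h\subset\mathfrak m$ over $K$ with the following two properties. It is crystalline at almost all places. For all $v$ in a set $\mathcal P_0$ of density one, it is Galois at $v$ and $\mathfrak h_v\supset\mathfrak g_p$.

**Theorem 2.2.** *The only envelope is $\mathfrak m$.*

### 2.2. Deduction of the main theorems.

**Lemma 2.3.** *An $\mathfrak m$-stable subspace $S\subset\mathbf t(V)$ which is crystalline at almost all places is Hodge.*

*Proof.* Let $E=\mathrm{End}_M(\mathbf t(V_B))$. Then $E\otimes K=\mathrm{End}_{\mathfrak m}(\mathbf t(V))$, and $\varphi_v$ acts on $E\otimes K_v$ through the Frobenius of $K_v$. Put
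$$J=\{f\in E\otimes K:\ \mathrm{im}f\subset S\}.$$
For almost all $v$, the space $J\otimes K_v$ is stable under $\varphi_v$. Hence any ratio $a\in K$ of Plücker coordinates of $J$ lies in $\mathbf Q_p\subset K_v$ for almost all $v$. Almost all primes then split completely in $\mathbf Q(a)$, so $a\in\mathbf Q$.

Thus $J=J_0\otimes K$ with $J_0\subset E$. By semisimplicity, $S$ is the sum of the images of the elements of $J$. We take $S_B=\sum_{f\in J_0}\mathrm{im}f$. ∎

*Proof of Theorem 1.4.* Let $S$ be arithmetic, and let $\mathfrak h$ be its stabiliser in $\mathfrak m$. Then $\mathfrak h$ is algebraic, and it is crystalline wherever $S$ is. Where $S$ is Galois, $\mathfrak h$ corresponds to the stabiliser of $S_v$ in $\mathfrak m_B\otimes\mathbf Q_p$, which is $\Gamma_K$-stable and contains $\mathfrak g_p$. So $\mathfrak h$ is an envelope. Theorem 2.2 shows that $S$ is $\mathfrak m$-stable, and Lemma 2.3 applies. ∎

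*Proof of Theorem 1.5.* The line $K\cdot(s,1)\subset\mathbf t(V)\oplus K$ is arithmetic, hence Hodge. The second projection is an isomorphism of Hodge structures $S_B\to\mathbf Q$. The inverse image $(s,1)$ of $1$ is therefore a Hodge class. ∎

*Proof of Theorem 1.6.* If Conjecture 1.1 holds, take $\mathfrak g=\mathfrak m$. Conversely, a subspace $\mathfrak g$ as in the statement is an envelope, so $\mathfrak g=\mathfrak m$. Thus $\mathfrak g_p=\mathfrak m_B\otimes\mathbf Q_p$ for almost all $p$. Equality for one prime implies equality for all [LP, Theorem 4.3]. ∎

## 3. An algebraicity criterion.

Let $L$ be a number field. For each place $w$, let $|\cdot|_w$ extend the usual real or $p$-adic absolute value, and put $n_w=[L_w:\mathbf Q_w]/[L:\mathbf Q]$. Let $t=(t_1,\dots,t_d)$ with $d\geq1$. For $a=\sum a_\alpha t^\alpha\in L_w[[t]]$ we set
$$\|a\|_{w,r}=\sup_\alpha|a_\alpha|_wr^{|\alpha|}\quad(w\nmid\infty),\qquad \|a\|_{w,r}=\sum_\alpha|a_\alpha|_wr^{|\alpha|}\quad(w\mid\infty).$$

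A *germ* is a formal immersion $f:\mathrm{Spf}\,L[[t]]\to\mathbf P^n_L$, and its *centre* is $f(0)$. Over $L_w$ it is given by a vector of power series, nonzero at $0$ and unique up to a unit. The germ is *integral at $w$* if this vector can be chosen in $O_w[[t]]^{n+1}$ with primitive constant term. It *contains a curve* if it contains a formal branch of an algebraic curve over $\overline L$.

**Definition 3.1.** A *system of radii* for $f$ is a family of numbers $0<r_w\leq1$ such that

* at each $w$, the germ has homogeneous coordinates of finite norm $\|\cdot\|_{w,r_w}$;
* for almost all $w$, we have $r_w=1$ and $f$ is integral at $w$.

Its *size* is $\sum_wn_w\log(1/r_w)$. The size is unchanged when $L$ is enlarged.

**Theorem 3.2.** *Let $f$ be a germ of dimension $d$ over $K$, with a system of radii. Let $\mathcal P$ be a set of finite places $v$ of $K$, with distinct residue characteristics $p$, at which $f$ is integral and $r_v=1$. Assume that*
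$$\sum_{v\in\mathcal P}\frac{\log p}{p}=\infty.$$
*For each $v\in\mathcal P$, let $(f_z)_{z\in\Omega_v}$ be a finite family of germs of dimension $d$ over a finite extension of $K$, with systems of radii $(r_{z,w})$. Assume the following, for a constant $\kappa\geq1$ independent of $v$.*

(a) *We have $\#\Omega_v\leq\kappa p^d$, and each $f_z$ with $z\in\Omega_v$ has size at most $\kappa\log p$.*

(b) *For each $w\mid v$, at least $p^d/2$ elements $z\in\Omega_v$ satisfy $f_z=f\circ\theta$ for some $d$-tuple of power series $\theta$ with $\|\theta_i\|_{w,r_{z,w}}\leq p^{-1/2p}$.*

(c) *The centres of $f$ and of all the $f_z$ are pairwise distinct.*

*Then $f$ or one of the $f_z$ contains a curve.*

Here and below, $1/2p$ means $1/(2p)$. The proof is postponed to Appendix A.

## 4. The Hodge locus of an envelope.

Fix an envelope $\mathfrak h$. Let $H\subset\mathrm{GL}(V)$ be the connected group with Lie algebra $\mathfrak h$. For $v\in\mathcal P_0$, let $H_v\subset M_{\mathbf Q_p}$ be the connected group with Lie algebra $\mathfrak h_v$. By §2.1, the group $\Gamma_K$ acts through $H_v(\mathbf Q_p)$.

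### 4.1. The group $H$.

**Lemma 4.1.** *The group $H$ is reductive, contains the scalars, and has commutant $\mathrm{End}(A)\otimes K$. The Hodge filtration of $V$ is split by a cocharacter $\mu$ of $H$.*

*Proof.* Take $v\in\mathcal P_0$. An $H_v$-stable subspace of $V_p$ is $\Gamma_K$-stable. By Faltings' theorem it is the image of an idempotent of $\mathrm{End}(A)\otimes\mathbf Q_p$, and this idempotent commutes with $H_v$. So $V_p$ is a faithful semisimple $H_v$-module with commutant $\mathrm{End}(A)\otimes\mathbf Q_p$. Transport by $c_v$ gives the first assertion.

The functor $D_{\rm dR}$ at $v$ is an exact filtered fibre functor on the representations of $H_v$, with automorphism group $H_{K_v}$. Its filtration is split by a cocharacter of $H_{K_v}$ [Sa, IV.2]. Hence $\mathfrak h\otimes K_v$ contains a projector onto $\mathrm{Fil}^1V\otimes K_v$. This is an affine-linear condition over $K$, so $\mathfrak h$ contains such a projector. It is the derivative of the required $\mu$. ∎

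Write $V=V^1\oplus V^0$, where $\mu$ has weight $i$ on $V^i$. For any $\mu$-stable subalgebra $\mathfrak a\subset\mathrm{End}(V)$, write $\mathfrak a=\mathfrak a^-\oplus\mathfrak a^0\oplus\mathfrak a^+$, with $\mathfrak a^-\subset\mathrm{Hom}(V^1,V^0)$. Put
$$d=\dim\mathfrak h^-=\dim\mathfrak h^+.$$
Since $\mu$ splits the Hodge filtration, it is $M(\mathbf C)$-conjugate to the Hodge cocharacter. Consequently,
$$\text{no proper normal $\mathbf Q$-subgroup of $M$ contains $\mu$.}\tag{1}$$

The quotient $\mathrm{GL}(V)/H$ is affine, and the scalars act trivially on it. We may therefore fix a tensor space $\mathbf t(V)$ and a vector $s\in\mathbf t(V)$ with closed orbit and stabiliser $H$, where $\mathbf t(V)$ is a sum of spaces $V^{\otimes r}\otimes V^{\vee\otimes r}$ with $r\leq r_0$. Put $I=\mathbf t(V)^H$. This subspace is crystalline wherever $\mathfrak h$ is.

### 4.2. The formal Hodge locus.

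Let $R$ be a $K$-algebra and $X\in\mathrm{Hom}(V^1,V^0)\otimes R$. The submodule $(1+X)V^1_R$ defines a filtration on $\mathbf t(V)\otimes R$. For this filtration,
$$I\subset\mathrm{Fil}^0\iff X\in\mathfrak h^-\otimes R.\tag{2}$$
Indeed, let $a\in I$ and let the group element $1-X$ act on it. Then $a$ has weight $0$ for $\mu$, while $(1-X)a-a$ has only negative weights. So the left-hand side says that $1-X$ fixes $I$, that is, $1-X\in H(R)$.

Let $\mathcal A$ be the moduli scheme of principally polarised abelian varieties of dimension $g$ with level $3$ structure. We fix an immersion $\mathcal A\subset\mathbf P^n$ over $O_K[1/3]$. Let $x\in\mathcal A(K)$ be the point defined by $A$.

The Gauss–Manin connection trivialises de Rham cohomology on the completion $\widehat{\mathcal A}_x$. The period map identifies $\widehat{\mathcal A}_x$ with the completion of the Lagrangian Grassmannian at $V^1$.

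**Definition 4.2.** The *Hodge locus* $Y\subset\widehat{\mathcal A}_x$ is the largest formal subscheme on which the horizontal extension of $I$ lies in $\mathrm{Fil}^0$.

By (2), it is smooth of dimension $d$ over $K$.

**Proposition 4.3.** *If $Y$ contains a curve, then $\mathfrak h_{\mathbf C}$ contains a nonzero ideal of $\mathfrak m^{\rm der}_{\mathbf C}$.*

*Proof.* Let $C\to\mathcal A_{\mathbf C}$ be a nonconstant map from a smooth connected curve, whose completion at a point $c$ maps into $Y$. On the universal cover of $C$, every $H$-invariant tensor remains in $\mathrm{Fil}^0$, by analytic continuation from $c$. This applies to the Hodge classes of $A$, so $M$ is the generic Mumford–Tate group on $C$.

By the normality theorem of Deligne and André [An, Theorem 1], the Lie algebra $\mathfrak n$ of the algebraic monodromy group of $C$ is an ideal of $\mathfrak m^{\rm der}_{\mathbf C}$, defined over $\mathbf Q$. It is nonzero, because a family with finite monodromy has constant period map. By (1), $\mu$ does not centralise $\mathfrak n$, so $\mathfrak n^-\neq0$.

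For every monodromy element $\gamma$, the space $I$ lies in $\mathrm{Fil}^0$ for the filtration defined by $\gamma V^1$. This condition on $\gamma$ is Zariski closed. It thus holds for $\gamma=1+X$ with $X\in\mathfrak n^-$, and (2) gives $\mathfrak n^-\subset\mathfrak h_{\mathbf C}$.

Now $\mathfrak b=\mathfrak n\cap\mathfrak h_{\mathbf C}$ is an ideal of the reductive algebra $\mathfrak h_{\mathbf C}$. Hence
$$\dim\mathfrak b^+=\dim\mathfrak b^-=\dim\mathfrak n^-=\dim\mathfrak n^+ .$$
So $\mathfrak h_{\mathbf C}$ contains both $\mathfrak n^-$ and $\mathfrak n^+$. These generate a nonzero ideal of $\mathfrak n$, which is an ideal of $\mathfrak m^{\rm der}_{\mathbf C}$. ∎

### 4.3. Integrality of the Hodge locus.

*Until the end of Section 5 we assume that $d\geq1$.*

Choose an integer $N$, divisible by $6$ and by the discriminant of $K$, such that the following hold over $O=O_K[1/N]$.

* The point $x$ extends to $O$, and $\mathfrak h$ is crystalline at every finite $v\nmid N$.
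* The de Rham lattice $\Lambda\subset V$ is free and splits under $\mu$ as $\Lambda^1\oplus\Lambda^0$, and $s\in\mathbf t(\Lambda)$.
* The stabiliser $\mathcal H\subset\mathrm{GL}(\Lambda)$ of $s$ is reductive with connected fibres, and the orbit map $\mathrm{GL}(\Lambda)/\mathcal H\to\mathbf t(\Lambda)$ is a closed immersion.
* There are étale coordinates $\tau_1,\dots,\tau_m$ on $\mathcal A_O$ along $x$, vanishing on $x$, such that $d\tau_1,\dots,d\tau_d$ form a basis of the dual of $T_xY\cap T_x\mathcal A_O$.

Let $\iota:\mathrm{Spf}\,K[[t]]\to Y$ be the parametrisation with $\tau_i\circ\iota=t_i$ for $i\leq d$. It converges near $0$ at every place, by Cauchy's theorem for the Gauss–Manin connection and the implicit function theorem.

We recall the deformation theory of Faltings [Fa2, §7] and Kisin [Ki, §1.5]. Let $p>2$ and $W=W(\overline{\mathbf F}_p)$, and let $\mathcal G$ be a $p$-divisible group over $W$. Let $(s_\alpha)$ be Frobenius-invariant tensors on its Dieudonné module. Suppose that their stabiliser is connected reductive and contains a cocharacter splitting the Hodge filtration. Let $d$ be the dimension of the associated flag variety.

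The universal deformation ring $R^{\rm univ}$ of the special fibre then has a quotient $R_{\mathcal H}$, a power series ring in $d$ variables over $W$, with these properties.

**(D1)** The group $\mathcal G$ is a point of $R_{\mathcal H}$. Over $R_{\mathcal H}$, the $s_\alpha$ extend to horizontal Frobenius-invariant tensors lying in $\mathrm{Fil}^0$.

**(D2)** ([Ki, Corollary 1.5.11].) Let $\mathcal G'$ be a deformation over the integers of a finite extension of $W[1/p]$. Suppose that the $s_\alpha$ correspond to Galois-invariant tensors on the lattice $T_p\mathcal G'$, with reductive stabiliser in $\mathrm{GL}(T_p\mathcal G')$. Then $\mathcal G'$ is a point of $R_{\mathcal H}$.

**Proposition 4.4.** *Let $v\nmid N$ be a finite place. The above applies to $A[p^\infty]$ and a basis $(s_\alpha)$ of $I_W=(I\otimes_K W[1/p])\cap\mathbf t(\Lambda\otimes W)$. The series $\tau_j\circ\iota$ have coefficients in $O_v$, and $\iota$ identifies $\mathrm{Spf}\,W[[t]]$ with $\mathrm{Spf}\,R_{\mathcal H}$.*

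*Proof.* By strong divisibility, $\varphi_v\circ\mu(p)^{-1}$ is a semilinear automorphism of $\Lambda\otimes W$. On $I\otimes W[1/p]$ it induces $\varphi_v$, which preserves this space. Thus $\varphi_v$ is bijective on $I_W$, and $I_W$ has an invariant basis $(s_\alpha)$. Its stabiliser is $\mathcal H_W$, which contains $\mu$.

The period map identifies the completion of $R^{\rm univ}[1/p]$ at $x$ with the completion of the full Grassmannian. By (D1) and (2), the completion of $R_{\mathcal H}[1/p]$ at $x$ defines a subscheme of $Y_{W[1/p]}$. Both are smooth of dimension $d$, so they are equal. Since $R_{\mathcal H}$ injects into this completion, $\mathrm{Spf}\,R_{\mathcal H}$ lies in the polarised deformation space $\mathrm{Spf}\,W[[\tau_1,\dots,\tau_m]]$.

The tangent module of $\mathrm{Spf}\,R_{\mathcal H}$ along $x$ is a direct summand with generic fibre $T_xY$. So $\tau_1,\dots,\tau_d$ are coordinates on it, which gives the result. ∎

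## 5. Galois orbits in the Hecke orbit and their internality.

Let $\mathcal P\subset\mathcal P_0$ consist of places $v\nmid N$ with $K_v=\mathbf Q_p$ and $p>\max(2g,r_0+1)$. We keep one such place above each prime that admits one. Since $\mathcal P_0$ has density one,
$$\sum_{v\in\mathcal P}\frac{\log p}{p}=\infty.$$
These primes satisfy $p\equiv1\bmod3$.

Fix $v\in\mathcal P$ and an embedding $\overline K\subset\mathbf C_p$ above $v$. Put $\Lambda_v=\Lambda\otimes_O\mathbf Z_p$ and $\Lambda_{\text{ét}}=H^1(A_{\overline K},\mathbf Z_p)$.

### 5.1. A Galois-stable set of Hecke translates.

**Lemma 5.1.** *There is an isomorphism $\gamma:\Lambda_v\to\Lambda_{\text{ét}}$ such that $c_v\circ\gamma\in H(B_{\rm dR})$.*

*Proof.* The Galois action on $\mathbf t(V_p)^{H_v}$ is trivial. Hence $c_v$ identifies this space with $I\otimes_K\mathbf Q_p$, and $\varphi_v$ is the identity on the latter. Put $s_{\text{ét}}=c_v^{-1}(s)$.

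We claim that $s_{\text{ét}}\in\mathbf t(\Lambda_{\text{ét}})$. Let $\beta\in A_{\rm cris}$ be the cyclotomic period. By [Fa2, Theorem 7], $c_v^{-1}$ maps $\Lambda_v\otimes A_{\rm cris}$ into $\Lambda_{\text{ét}}\otimes A_{\rm cris}$, with cokernel killed by $\beta$. Thus $\beta^{r_0}s_{\text{ét}}$ has coordinates in $A_{\rm cris}$. But $\beta^{r_0}\notin pA_{\rm cris}$, because its image in $\mathrm{gr}^{r_0}A_{\rm cris}\simeq O_{\mathbf C_p}$ has valuation $r_0/(p-1)<1$. The claim follows.

After a choice of bases, $s_{\text{ét}}$ lies geometrically in the orbit of $s$. This orbit is closed over $\mathbf Z_p$, so $s_{\text{ét}}$ is a $\mathbf Z_p$-point of it. The isomorphisms $\Lambda_v\to\Lambda_{\text{ét}}$ taking $s$ to $s_{\text{ét}}$ therefore form an $\mathcal H$-torsor over $\mathbf Z_p$. It is trivial by Lang's theorem and Hensel's lemma. ∎

From now on we identify $\Lambda_v$ with $\Lambda_{\text{ét}}$ through $\gamma$. Then $\Gamma_K$ acts through $\mathcal H(\mathbf Z_p)$. Hence
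$$\Omega_v=\{h(\Lambda^1_v/p):h\in\mathcal H(\mathbf F_p)\}$$
is a $\Gamma_K$-stable set of Lagrangian subspaces of $\Lambda_{\text{ét}}/p=A[p]^\vee$. It consists of $\mathbf F_p$-points of a fixed projective $O$-scheme of relative dimension $d$. So $\#\Omega_v=O(p^d)$.

For $U\in\Omega_v$, consider the isogenies
$$A\xrightarrow{\ \pi\ }A_U=A/U^\perp\xrightarrow{\ \pi'\ }A,\qquad\pi'\pi=p.$$
We give $A_U$ its natural principal polarisation, and the level structure respected by $\pi'$. This defines a point $x_U\in\mathcal A(\overline K)$. The map $\pi^*$ identifies $H^1(A_U,\mathbf Z_p)$ with the inverse image $\Lambda_U\subset\Lambda_{\text{ét}}$ of $U$, and
$$\Lambda_U=h\cdot p\mu(p)^{-1}\Lambda_{\text{ét}}\quad\text{for some }h\in\mathcal H(\mathbf Z_p).\tag{3}$$

**Lemma 5.2.** *The points $x$ and $x_U$, for $v\in\mathcal P$ and $U\in\Omega_v$, are pairwise distinct.*

*Proof.* Suppose that $x_U$ equals $x$ or $x_{U'}$. The corresponding isomorphism gives an element $e\in(\mathrm{End}(A)\otimes\mathbf Q)^\times$. If $U'\in\Omega_v$, it satisfies $e\Lambda_U=\Lambda_{U'}$. In the other cases it satisfies $e\Lambda_U=\Lambda_{\text{ét}}$. As $e$ commutes with $H_v$, the two lattices have the same stabiliser in $\mathcal H(\mathbf Z_p)$.

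The stabiliser of $U$ in $\mathcal H(\mathbf F_p)$ is a parabolic subgroup. It is proper since $d\geq1$, which excludes $e\Lambda_U=\Lambda_{\text{ét}}$. It is its own normaliser, which forces $U'=U$ in the remaining case. ∎

The Hecke correspondence of Lagrangian subgroups of the $p$-torsion has both projections finite étale away from $3p$. So $\iota$ lifts uniquely to this correspondence through $(A,U^\perp)$. The second projection gives a germ $\iota_U$ centred at $x_U$, defined over $K(A[p])$.

Isogenies respect the connection and the Hodge filtration. The image $Y_U$ of $\iota_U$ is therefore the Hodge locus of $\pi'^*I$ at $x_U$. Since the correspondence is algebraic,
$$Y_U\text{ contains a curve if and only if }Y\text{ does.}\tag{4}$$

### 5.2. The size of the translated germs.

**Lemma 5.3.** *The germ $\iota_U$ has a system of radii of size $2\log p+O(1)$, uniformly in $v$ and $U$, with $r_w=p^{-2}$ for $w\mid p$. At these places, $\iota_U$ is defined over $O_w[[t/p^2]]$ and is constant modulo $p$.*

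*Proof.* We distinguish three kinds of places.

*The places $w\nmid Np\infty$.* The germ $\iota$ is integral and the correspondence is finite étale. So $\iota_U$ is integral, and we take $r_w=1$.

*The places $w\mid N\infty$.* It suffices to find a polydisc, independent of $p$, on which $\iota$ converges and the $p$-torsion of the family is geometrically constant. Line bundles on polydiscs are trivial, so homogeneous coordinates will exist there. At an archimedean place, any small enough polydisc will do.

Let $w$ have residue characteristic $\ell\mid N$, and choose $n'\in\{3,4\}$ prime to $\ell$. After extending the ground field and shrinking the polydisc, the family has a level $n'$ structure. It then maps to a smooth toroidal compactification over $\mathbf Z_\ell[\zeta_{n'}]$, whose boundary is a relative normal crossings divisor [FC, IV.6.7]. Shrink again, so that the image lies in one residue disc and each local boundary equation $q_j$ satisfies $|q_j/q_j(x)-1|_w<1$. These choices do not involve $p$.

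The $p$-torsion is finite étale outside the boundary, whose generic points have characteristic zero. By Abhyankar's lemma, it is trivialised over the strict henselisation by adjoining roots of the $q_j$ of order prime to $\ell$. Such roots exist on the polydisc after an extension of the ground field, as required.

*The places $w\mid p$.* Put $t=p^2u$, $R=O_w[[u]]$ and $J=(u)R$. The ideals $p^2J\subset pJ$ have topologically nilpotent divided powers. The family defined by $\iota$ is constant modulo $p^2J$. In the crystalline trivialisation, its Hodge filtration is $(1+p^2X)\Lambda^1_R$, where $X$ has entries in $J$.

Let $j=\pi'^*$ on de Rham cohomology over $O_w$. Both $j$ and $pj^{-1}=\pi^*$ are integral, so
$$j(1+p^2X)j^{-1}\equiv1\pmod{pJ}.$$
Apply this automorphism to the Hodge filtration of $A_U$. We obtain a Lagrangian direct summand containing $j(1+p^2X)\Lambda^1_R$.

By Grothendieck–Messing theory [Me], this summand defines a polarised deformation of $A_U$ over $R$, constant modulo $pJ$, to which $\pi'$ lifts. The correspondence is étale in characteristic zero, so this deformation is $\iota_U$. ∎

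### 5.3. Internality.

The Hodge–Tate map $\alpha:T_pA\otimes O_{\mathbf C_p}\to\omega_{A^\vee}\otimes O_{\mathbf C_p}$ is functorial in $A$. For $p>2$, its cokernel is killed by $p^{1/(p-1)}$ [Far, Théorème II.1.1]. We call $U\in\Omega_v$ *transverse* if $U^\perp\otimes\overline{\mathbf F}_p$ is complementary to the reduction of $\ker\alpha$.

**Lemma 5.4.** *At least $p^d/2$ elements of $\Omega_v$ are transverse.*

*Proof.* The annihilator $Q$ of $\ker\alpha$ is the Hodge–Tate summand of weight zero in $V_p\otimes\mathbf C_p$. After trivialising $\mathbf C_p(1)$, the graded comparison isomorphism maps $V_p\otimes\mathbf C_p$ to $(V^1\oplus V^0)\otimes\mathbf C_p$. It takes $Q$ to $V^0$ and $s_{\text{ét}}$ to $s$. Under our identification it is therefore an element of $H(\mathbf C_p)$. By properness of the flag scheme, $Q$ reduces to $h\Lambda^0$ for some $h\in\mathcal H(\overline{\mathbf F}_p)$.

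The subspace $U$ is transverse exactly when it is complementary to $h\Lambda^0$. This is an open condition on the irreducible variety $\mathcal H\cdot\Lambda^1$ over $\overline{\mathbf F}_p$, and it holds at $h\Lambda^1$.

The open cell $\{(1+X)\Lambda^1\}$ of this variety is an affine space of dimension $d$. On it, the condition is the non-vanishing of a nonzero polynomial in $X$ of degree at most $g$. Such a polynomial has at most $gp^{d-1}\leq p^d/2$ zeros in $\mathbf F_p^d$. ∎

**Proposition 5.5.** *If $U$ is transverse, then $\iota_U=\iota\circ\theta$, where $\|\theta_i\|_{w,p^{-2}}\leq p^{-1/2p}$ at the place $w$ defined by $\overline K\subset\mathbf C_p$.*

*Proof.* *First step: $x_U$ is close to $x$.* We work over $O_{\mathbf C_p}$, and we identify $A$ and $A_U$ with their duals. The dual of $\pi'$ is then $\pi$.

The image of $T_pA_U$ under $\pi'$ is the inverse image of $U^\perp$ in $T_pA$. By transversality and Nakayama's lemma, this image and $\ker\alpha$ together span $T_pA\otimes O_{\mathbf C_p}$. The functoriality of $\alpha$ gives
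$$p^{1/(p-1)}\omega_A\subset\mathrm{im}\,\alpha\subset\pi^*\omega_{A_U}.$$
Applying $\pi'^*$, we find
$$\pi'^*\omega_A\subset p^{1-1/(p-1)}\omega_{A_U}\subset p^{1/2}\omega_{A_U}.$$

Over $R_0=O_{\mathbf C_p}/p^{1/2}$, the isogeny $\pi'$ thus has zero differential, and so it kills the kernel of Frobenius. It has degree $p^g$. Hence it is the relative Frobenius followed by an isomorphism $A_U^{(p)}\simeq A$, which respects polarisations and level structures. In other words, the Frobenius of $\mathcal A_{\mathbf F_p}$ takes $x_U$ to $x$ in $\mathcal A(R_0)$.

The reduction of $x$ is an $\mathbf F_p$-point. It follows that $x_U$ has the same reduction, and that $\pi'$ reduces to the Frobenius endomorphism of $A_{\mathbf F_p}$. Moreover $\tau_j(x_U)^p=\tau_j(x)=0$ in $R_0$, so
$$|\tau_j(x_U)|\leq p^{-1/2p}.\tag{5}$$

*Second step: $x_U$ is a point of $R_{\mathcal H}$.* Take for $(s_\alpha)$ a basis of $(I\otimes_K\mathbf Q_p)\cap\mathbf t(\Lambda_v)$. The Frobenius endomorphism acts on $\Lambda_v$ as $\varphi_v$, so it fixes these tensors. By functoriality, the comparison isomorphism for $A_U$ matches $s_\alpha$ with $\pi'^*\gamma(s_\alpha)$.

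Under $\pi^*$, these étale tensors become the $\gamma(s_\alpha)$, regarded on the lattice $\Lambda_U$. By (3), this lattice is a translate of $\Lambda_{\text{ét}}$ by an element of $H(\mathbf Q_p)$. The tensors are therefore integral on it, with reductive stabiliser, and (D2) applies.

*Third step: the germs agree.* By the functoriality of the Berthelot–Ogus isomorphism [BO], the horizontal tensors of (D1) take the values $\pi'^*s_\alpha$ at $x_U$. So the completion of the generic fibre of $\mathrm{Spf}\,R_{\mathcal H}$ at $x_U$ is contained in $Y_U$. Both are smooth of dimension $d$, hence equal.

By Proposition 4.4, we obtain $\iota_U=\iota\circ\theta$ with $\theta_i=\tau_i\circ\iota_U$. Lemma 5.3 shows that $\theta_i\in\tau_i(x_U)+pO_w[[t/p^2]]$, and (5) gives the bound. ∎

This argument does not require ordinary reduction at $v$.

## 6. Proof of Theorem 2.2.

### 6.1. Invoking the criterion.

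**Proposition 6.1.** *Suppose that there is an envelope $\mathfrak h$ such that $\mathfrak h_{\mathbf C}$ contains no nonzero ideal of $\mathfrak m^{\rm der}_{\mathbf C}$. Then $M$ is a torus.*

*Proof.* Suppose first that $d\geq1$. We apply Theorem 3.2 to $\iota$ and to the germs $(\iota_U)_{U\in\Omega_v}$.

* The germ $\iota$ has a system of radii and is integral at the places of $\mathcal P$, by §4.3.
* Hypothesis (a) follows from §5.1 and Lemma 5.3.
* Lemma 5.4 and Proposition 5.5 give (b) at one place of $K(A[p])$ above $v$. The group $\Gamma_K$ permutes these places transitively, preserves $\Omega_v$ and fixes $\iota$. So (b) holds at all of them.
* Hypothesis (c) is Lemma 5.2.

By (4), we conclude that $Y$ contains a curve. This contradicts Proposition 4.3.

Hence $d=0$, and $\mu$ is central in $H$. By Lemma 4.1 it takes its values in the units of $\mathrm{End}(A)\otimes K$, so it is central in $M$. By (1), $M$ is a torus. ∎

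### 6.2. Getting rid of the ideals contained in $\mathfrak h$.

Let $\mathfrak h$ be any envelope, and let $\mathfrak c$ be the largest ideal of $\mathfrak m^{\rm der}$ contained in $\mathfrak h$. Its formation commutes with extension of scalars, so it is crystalline at almost all places. By Lemma 2.3, we have a decomposition into Hodge ideals
$$\mathfrak m=\mathfrak z\oplus\mathfrak c\oplus\mathfrak a,$$
where $\mathfrak z$ is the centre and $\mathfrak a$ is semisimple.

Let $\overline{\mathfrak h}$ be the projection of $\mathfrak h$ to $\mathfrak a$. It contains no nonzero ideal of $\mathfrak a$, even over $\mathbf C$. Indeed, such an ideal $\mathfrak b$ would lie in $\mathfrak h+\mathfrak z$. Then $\mathfrak b=[\mathfrak b,\mathfrak b]\subset\mathfrak h$, contrary to the maximality of $\mathfrak c$.

Suppose that $\mathfrak a\neq0$. We use Deligne's construction, as in [Co]. Each $\mathbf Q$-simple factor of the adjoint Shimura datum of $A$ is the adjoint of a datum of Hodge type [De1, 2.3.8–2.3.10]. For each factor occurring in $\mathfrak a$, lift the point defined by $A$ to such a datum. The lift is algebraic, because the map of Shimura varieties is finite and defined over $\overline{\mathbf Q}$.

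The product of the corresponding abelian varieties is an abelian variety $A'$ over $\overline K$. Its Mumford–Tate algebra is $\mathfrak m'_B=\mathfrak z'_B\oplus\mathfrak a'_B$, with centre $\mathfrak z'_B$. There is an isomorphism $j:\mathfrak a_B\to\mathfrak a'_B$ of Lie algebras and of Hodge structures.

Enlarge $K$ so that §2.1 applies to $A'$ and to $A\times A'$. Then $j$ is compatible with $\Gamma_K$, with the $c_v$ and with the $\varphi_v$. In particular it matches the projections of $\mathfrak g_p(A)$ and $\mathfrak g_p(A')$, since these are determined by the adjoint Galois actions.

It follows that $\mathfrak z'\oplus j(\overline{\mathfrak h})$ is an envelope for $A'$ to which Proposition 6.1 applies. So $\mathfrak a'=0$, a contradiction.

We have shown that $\mathfrak m^{\rm der}\subset\mathfrak h$. Then $\mathfrak h$ is an ideal of $\mathfrak m$, and it is Hodge by Lemma 2.3. Thus $H_{\mathbf C}$ comes from a normal $\mathbf Q$-subgroup of $M$ containing $\mu$. By (1), $\mathfrak h=\mathfrak m$. ∎

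## Appendix A. Proof of the algebraicity criterion.

### A.1. Interpolation on germs without curves.

The next lemma uses Seshadri constants of ideals, in the sense of [CEL].

**Lemma A.1.** *Let $Y_1,\dots,Y_b$ be germs in $\mathbf P^n$ over $\overline{\mathbf Q}$, with distinct centres $y_j$, none of which contains a curve. There is a sequence of pairs of integers $(k,T)$, with $T\to\infty$ and $k/T\to0$, for which the restriction map*
$$H^0(\mathbf P^n,\mathcal O(k))\longrightarrow\bigoplus_j\mathcal O_{Y_j}/\mathfrak m_{y_j}^T$$
*is surjective.*

*Proof.* Let $J_j$ be the ideal of $Y_j$ in the completed local ring at $y_j$. Let $\mathcal I_i$ be the ideal sheaf, cosupported on the centres, with completed stalks $J_j+\mathfrak m_{y_j}^i$. For an integral curve $C$, let $e_i(C)$ be the degree of the divisor defined by $\mathcal I_i$ on the normalisation of $C$. Put
$$\sigma_i=\sup_C\frac{e_i(C)}{\deg C}.$$
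Each branch of $C$ at $y_j$ contributes $\min(\mathrm{ord}\,J_j,\ i\cdot\mathrm{ord}\,\mathfrak m_{y_j})$ to $e_i(C)$. So $e_i(C)/i$ is non-increasing in $i$, and $\sigma_1\leq b$.

*We claim that $\sigma_i/i\to0$.* Otherwise, for some $c>0$, the sets
$$\mathcal C_i=\{C:e_i(C)\geq ci\deg C\}$$
are all nonempty. They decrease with $i$, so the Zariski closure of the union of the curves in $\mathcal C_i$ is eventually constant. Let $Z$ be an irreducible component of this closure, of dimension $e\geq1$. For all large $i$, the curves of $\mathcal C_i$ lying in $Z$ are dense in $Z$.

Each formal intersection $Z\cap Y_j$ has dimension less than $e$. If not, $Y_j$ would contain a formal branch of $Z$. This branch corresponds to a point of the normalisation of $Z$, and any curve through that point would give a curve in $Y_j$.

Consequently $\mathcal O_Z/\mathcal I_i\mathcal O_Z$ has length $O(i^{e-1})$. On the other hand, the forms of degree $k=\lfloor ci/2\rfloor$ restrict on $Z$ to a space of dimension $\gg i^e$. For large $i$, there is thus a nonzero section of $\mathcal I_i\mathcal O_Z(k)$. It vanishes on each $C\in\mathcal C_i$ lying in $Z$, since $e_i(C)>k\deg C$. This contradicts density, and the claim is proved.

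Now blow up $\mathcal I_i$. Let $E$ be the exceptional divisor and $D$ the pullback of a hyperplane. With $a=\lceil\sigma_i\rceil$, the divisor $aD-E$ is nef. This follows from the definition of $\sigma_i$ for strict transforms of curves, and from the relative ampleness of $-E$ for contracted curves. As $a'D-E$ is ample for large $a'$, the divisor $(a+1)D-E$ is ample.

By Serre vanishing and [La, Lemma 5.4.24], we have
$$H^1\bigl(\mathbf P^n,\mathcal I_i^{\,l}(l(a+1))\bigr)=0\qquad(l\gg0).$$
Since $\mathcal I_i^{\,l}\mathcal O_{Y_j}=\mathfrak m_{y_j}^{il}\mathcal O_{Y_j}$, the restriction map is surjective for $k=l(a+1)$ and $T=li$. Finally $k/T\leq(\sigma_i+2)/i$, which tends to $0$. ∎

### A.2. The interpolation determinant.

*Proof of Theorem 3.2.* Suppose that none of the germs contains a curve. Let $\sigma$ be the size of $f$, and put
$$\delta=[K:\mathbf Q],\qquad\varepsilon=\frac1{8\kappa^2\delta}.$$
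Fix a finite subset $\mathcal Q\subset\mathcal P$, and a number field $L$ over which all the germs indexed by $\mathcal Q$ are defined. Choose homogeneous coordinates over $L$ for each germ.

Let $(k,T)$ run through a sequence given by Lemma A.1 for these germs and $f$. Put $T_p=\lfloor\varepsilon T/p\rfloor$. Let $\nu(T)=\binom{T+d-1}{d}$ be the number of monomials in $t$ of degree less than $T$.

Form a matrix whose columns are indexed by the monomials $F$ of degree $k$ on $\mathbf P^n$. Its rows record

* the coefficient of $t^\alpha$ in $F(f)$, for $|\alpha|<T$;
* the coefficient of $t^\alpha$ in $F(f_z)$, for $v\in\mathcal Q$, $z\in\Omega_v$ and $|\alpha|<T_p$.

By the lemma, the rows are independent. Let $\Delta\in L^\times$ be a maximal minor. Its order is $\rho=O(T^d)$.

*The estimate at an arbitrary place.* Multiplying the coordinates of one germ by a unit $u\in L_w[[t]]$ acts on its block of rows by a triangular matrix with diagonal entries $u(0)^k$. We may therefore compute $\Delta$ using the coordinates of Definition 3.1, at the cost of $O(k\rho)$ in $\log|\Delta|_w$. This cost is zero for almost all $w$.

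The norms $\|\cdot\|_{w,r}$ are submultiplicative. In these coordinates, an entry in the row $(z,\alpha)$ is thus bounded by $C_w^k\,r_{z,w}^{-|\alpha|}$, where $C_w$ is independent of $T$ and equals $1$ for almost all $w$. The same holds for the rows of $f$. Expanding the determinant gives
$$\log|\Delta|_w\leq\nu(T)\,T\log\frac1{r_w}+\sum_{v\in\mathcal Q}\sum_{z\in\Omega_v}\nu(T_p)\,T_p\log\frac1{r_{z,w}}+\eta_w,\tag{6}$$
where
$$\sum_wn_w\eta_w=O(k\rho+\rho\log\rho)=o(T^{d+1}).$$
The implied constants may depend on $\mathcal Q$.

*The gain at a place $w$ above $v\in\mathcal Q$.* Use integral coordinates for $f$. For each $z$ as in (b), use their composite with $\theta$ as coordinates for $f_z$. If $F(f)=\sum a_\beta t^\beta$, then $|a_\beta|_w\leq1$ and
$$F(f_z)=\sum_{|\beta|<T}a_\beta\theta^\beta+\sum_{|\beta|\geq T}a_\beta\theta^\beta .$$

The first sum contributes to each row $(z,\alpha)$ a linear combination of the rows of $f$, with coefficients independent of $F$. We subtract it without changing the determinant. The second sum has norm at most $p^{-T/2p}$ at radius $r_{z,w}$.

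This improves the bound on at least $\frac12p^d\nu(T_p)$ rows. At such a place we may therefore subtract from the right-hand side of (6) the quantity
$$\frac{p^d}2\,\nu(T_p)\,\frac{T\log p}{2p}.$$

*The product formula.* We have $\sum_{w\mid v}n_w\geq1/\delta$. Summing over all places and using (a), we obtain
$$0\leq\sigma\,\nu(T)\,T+\sum_{v\in\mathcal Q}p^d\nu(T_p)\log p\,\Bigl(\kappa^2T_p-\frac T{4\delta p}\Bigr)+o(T^{d+1}).$$
By the choice of $\varepsilon$, the expression in parentheses is at most $-T/(8\delta p)$. Moreover $p^d\nu(T_p)/\nu(T)\to\varepsilon^d$. Dividing by $\nu(T)T$ and passing to the limit, we find
$$\frac{\varepsilon^d}{8\delta}\sum_{v\in\mathcal Q}\frac{\log p}p\leq\sigma.$$
Neither $\varepsilon$ nor $\sigma$ depends on $\mathcal Q$. This contradicts the divergence of the series over $\mathcal P$. ∎
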